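\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\cs}{cs}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Sc}{\overline{\mathrm{Scal}}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\R}{\mathbf{R}}

\begin{document}

\title[A quantitative Burago--Ivanov theorem]
{Sharp bounds in E.~Hopf rigidity and a quantitative Burago--Ivanov theorem}
\author{Claude}
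\date{Autonomous unpublished manuscript}

\begin{abstract}
We bound from below the fraction $\delta$ of the phase space occupied
by orbits with conjugate points. For any Riemannian torus of bounded
curvature and diameter, $\delta$ dominates the squared $H^{-1/2}$ norm
of the Ricci tensor and, when it is small, the squared $H^{3/2}$
distance to a flat metric. This answers a question of M.~Bialy. The
Sobolev index and the power in the curvature bound are optimal. For
minimal geodesics, and for conformally flat metrics, the constant
depends on the dimension only. For planar convex billiards we prove a
bound which has the right order on all ellipses. In the hyperbolic
plane we remove the assumption of horocyclic convexity.
\end{abstract}

\maketitle

\section{Introduction and the results}

E.~Hopf \cite{H} proved that a two-torus without conjugate points is
flat. This was extended to conformally flat metrics on $\T^n$ in
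\cite{K,CF}, and to all metrics by Burago and Ivanov \cite{BI}. The
analogous theorems for convex billiards are due to Bialy \cite{B1,B2}.
In \cite{B3} Bialy made the rigidity quantitative for billiards and
for conformally flat tori, and asked for a quantitative form of the
Burago--Ivanov theorem.

In this paper we give such a form, with optimal exponents, and we
improve the bounds for billiards. The better exponents come from
resonant directions in the phase space. These are not seen when the
Riccati equation is integrated against a weight depending only on the
base point.

We keep the notation of \cite{B3}. The phase space is $\Omega$ and its
invariant measure is $\mu$. For a billiard table with boundary
$\gamma$, perimeter $P$, area $A$ and curvature $k$, we have
$d\mu=\sin\varphi\,dx\,d\varphi$ and $\mu(\Omega)=2P$. Here $x$ is
arclength and $\varphi\in(0,\pi)$ is the angle with $\gamma$. For a
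geodesic flow, $\Omega$ is the unit tangent bundle with the Liouville
measure.

\begin{definition}
An \emph{$m$-orbit} is a complete geodesic without conjugate points,
or a billiard orbit each finite piece of which has negative definite
second variation of length. Let $\M\subseteq\Omega$ be the closed
invariant set filled by $m$-orbits, and put
\[
\Delta=\Omega\setminus\M,\qquad \delta=\mu(\Delta)/\mu(\Omega).
\]
For a geodesic flow, $\delta_*\ge\delta$ is the fraction of geodesics
whose lifts to the universal cover are not globally minimizing.
\end{definition}

We begin with billiards on $\Sigma=\R^2,\mathbf S^2,\mathbf H^2$. In
these three cases $\sn r$ means $r$, $\sin r$, $\sinh r$
respectively, and $\cs=\sn'$, $\ct=\cs/\sn$.

\begin{theorem}\label{t1}
Let $\gamma\subset\Sigma$ be a simple closed $C^2$ curve of positive
curvature, contained in a hemisphere if $\Sigma=\mathbf S^2$.

1. If $\Sigma=\R^2$, then with an absolute constant $c>0$
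\begin{equation}\label{plane}
\Big(1-\frac{Pk_{\min}}{2\pi}\Big)\,\delta\ \ge\
c\,\Big(1-\frac{4\pi A}{P^2}\Big)^{3/4}.
\end{equation}
The two sides are comparable for all ellipses, so the exponent $3/4$
cannot be lowered.

2. For each $\Sigma$, if $r$ is the radius of the disc of area $A$,
\begin{equation}\label{curved}
\delta\ \ge\ \frac{\pi\sn r}{2(r+\sn r\cs r)}
\Big(1-\frac{2\pi\sn r}{P}\Big).
\end{equation}
\end{theorem}

\begin{remark}
The planar bounds of \cite{B3} are linear in the isoperimetric defect.
Bialy and Tsodikovich \cite{BT} proved a bound quadratic in the $L^2$
distance from the support function to those of circles. For an ellipse
of small eccentricity $e$ these bounds have order $e^4$, while
(\ref{plane}) gives the true order $e$. Dropping the first factor in
(\ref{plane}) leaves the exponent $3/4$ with no reference to
curvature. I do not know the best exponent in this weaker inequality.
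Ellipses show that it is at least $1/4$.
\end{remark}

\begin{remark}
For $\R^2$, (\ref{curved}) is the first bound of \cite{B3}. For
$\mathbf S^2$ and $\mathbf H^2$ the bounds of \cite{B3} involve
$k_{\min}$, and for $\mathbf H^2$ they require $k_{\min}>1$.
Inequality (\ref{curved}) removes this requirement, as asked in
\cite[Remark 3]{B3}.
\end{remark}

We turn to geodesic flows. Rescaling the metric changes neither
$\delta$ nor $\delta_*$, so we assume $|\sec|\le1$. The Riemannian
volume and the Liouville measure are normalized to have mass one. For
a tensor field $Y$ put
\[
\|Y\|_s^2=\int\langle(1+\LL)^sY,Y\rangle,\qquad \LL=\nabla^*\nabla,
\]
and let $\Sc$ be the mean scalar curvature.

\begin{theorem}\label{t2}
Let $g$ be a smooth metric on $\T^n$, $n\ge2$, with $|\sec|\le1$.
Below, $c_n,C_n>0$ depend only on $n$.

1. One always has $\delta_*\ge c_n\|\Ric\|_{-1/2}^2$.

2. If $\Sc\ge0$, in particular if $n=2$ or $g$ is conformally flat,
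then $\delta\ge c_n\|\Ric\|_{-1/2}^2$.

3. For every $D$ there is $\delta_0=\delta_0(n,D)>0$ such that, if
$\operatorname{diam}g\le D$ and $\delta\le\delta_0$, then some flat
metric $g_0$ satisfies
\[
\|\Ric\|_{-1/2}^2+\|g-g_0\|_{3/2}^2\le C_n\,\delta .
\]
Consequently every metric of diameter at most $D$ satisfies
\[
\delta\ \ge\ c(n,D)\,\|\Ric\|_{-1/2}^2,\qquad c(n,D)>0.
\]
\end{theorem}

The case $\delta=0$ of part 3 is the Burago--Ivanov theorem. The
exponents are optimal in the following sense.

\begin{corollary}\label{cor}
Let $s,p>0$, and consider metrics on $\T^n$ with $|\sec|\le1$.

1. A uniform bound $\delta_*\ge c\|\Ric\|_{-s}^p$ holds if and only if
$p\ge\max(2,1/s)$. The same is true for $\delta$ among metrics with
$\Sc\ge0$.

2. For $s\le1/2$, a uniform bound $\delta\ge c\|\Ric\|_{-s}^p$ holds
among metrics of diameter at most $D$ if and only if $p\ge1/s$.
\end{corollary}

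\begin{example}\label{ex}
For $g=(1+\varepsilon\cos x_1)\sum dx_j^2$ the bounds of
\cite[Theorem 1.2]{B3} are $O(\varepsilon)$ for every choice of the
weight. After rescaling $g$, Theorem \ref{t2} gives
$\delta\ge c\sqrt\varepsilon$, which is the true order.
\end{example}

\begin{remark}
The constants $c_n,C_n$ could be computed from the proofs. The
threshold $\delta_0$ comes from a compactness argument and is not
explicit. I have not been able to decide whether part 1 of Theorem
\ref{t2} holds with $\delta$ in place of $\delta_*$ when $n\ge3$,
that is, whether the dependence on the diameter can be removed.
\end{remark}

\begin{remark}
The use of the John ellipsoid of the stable norm is the idea of
\cite{BI}. Harmonic forms are compared with the stable norm in
systolic geometry, see \cite{BK}. The recursion on spherical harmonics
in Section 4 follows the study of the Beurling transform by Paternain,
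Salo and Uhlmann \cite{PSU}. A related gain of half a derivative, for
the ray transform in non-positive curvature, is proved in \cite{PS}.
\end{remark}

Theorem \ref{t1} is proved in Sections 2 and 3, Theorem \ref{t2} in
Sections 4--6, and Corollary \ref{cor} in Section 7.

\section{Estimates for planar billiards}

Let $T$ be the billiard map and $L$ the length of a chord. Every
$m$-orbit carries a positive discrete Jacobi field, and the
corresponding infinitesimal beam focuses inside each chord. This gives
a measurable function $a$ on $\M$, with $0<a<L$, such that $a$ and
$b=(L-a)\circ T^{-1}$ satisfy the mirror equation
\begin{equation}\label{mirror}
\ct a+\ct b=\frac{2k}{\sin\varphi}.
\end{equation}
See \cite{W,B2,B3}. The construction works on all three surfaces and
does not use $k>1$.

In this section $\Sigma=\R^2$, and $c,C$ are absolute constants. Scale
so that $P=2\pi$ and put the origin at the Steiner point. Let
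$h(\psi)$ be the support function and $\rho=h+h''=1/k$. Then
$0<h\le\pi$, $|h'|\le\pi$, and the Fourier coefficients satisfy
$\hat h_0=1$, $\hat h_{\pm1}=0$. Write $\|\cdot\|$ for the norm of
$L^2(d\psi)$, and put
\[
v=\|h'\|,\qquad E=(1-k_{\min})\delta\le1 .
\]
We have $\|h-1\|\le v/2$ and
$P^2-4\pi A=2\pi(v^2-\|h-1\|^2)\le2\pi v^2$. So it suffices to prove
$E\ge cv^{3/2}$, and we may assume $v>0$.

\subsection*{The integrated equation}
As in \cite{BT}, describe an oriented line by the angle $\phi$ of its
normal and its signed distance $p$ from the origin. The outgoing and
incoming lines at $(\psi,\varphi)$ are
\[
\phi_\pm=\psi\pm\varphi,\qquad p_\pm=h\cos\varphi\pm h'\sin\varphi,
\]
and $d\mu=\rho\sin\varphi\,d\psi\,d\varphi$. Subscripts $\pm$ denote
the values of a function on these two lines. On $\M$ let $\omega$ be
the coordinate of the focusing point on the chord, measured from the
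foot of the perpendicular from the origin. Put $\omega=0$ on $\Delta$.
Then $|\omega|\le\pi$, and on $\M$
\[
\omega_+=h'\cos\varphi-h\sin\varphi+a,\qquad
\omega_-=h'\cos\varphi+h\sin\varphi-b .
\]
By (\ref{mirror}), $a+b=2\rho\sin\varphi+(a-b)^2/(a+b)$. Split
$h''=F+G$, where $F=\min(h'',6)$, so that $|F|\le6$ and $G\ge0$. On
$\M$ we obtain
\begin{equation}\label{om}
\omega_+-\omega_-=2F\sin\varphi+q,\qquad
\omega_++\omega_-=2h'\cos\varphi+a-b,
\end{equation}
where $q=2G\sin\varphi+(a-b)^2/(a+b)$. The first equation shows that
$q$ is bounded by an absolute constant. Thus, on all of $\Omega$,
\begin{equation}\label{coh}
2F\sin\varphi=\omega_+-\omega_-+e,
\end{equation}
with $e=-q\le0$ on $\M$ and $e=2F\sin\varphi$ on $\Delta$.

Since $\hat h_m=\hat\rho_m/(1-m^2)$ for $|m|\ge2$, we have
$|h-1|\le C\|\rho-1\|_{L^1}\le C(\rho_{\max}-1)$. Together with
$F\le6$ this gives $F\le C(1-k_{\min})$. Hence the positive part of
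$e$ has integral at most $CE$. Next,
\[
v^2=\int(1-h)(F+G)\,d\psi\le\tfrac12v\|F\|+\|G\|_{L^1},
\]
so $v^2\le\frac14\|F\|^2+2\|G\|_{L^1}$. By (\ref{coh}) and the
invariance of $\mu$,
\begin{align*}
\frac1\pi\int e\,d\mu=\int F\rho\,d\psi
&=\|F\|^2+6\|G\|_{L^1}-v^2-\int Gh\,d\psi\\
&\ge\tfrac34\big(\|F\|^2+\|G\|_{L^1}\big).
\end{align*}
Therefore
\begin{equation}\label{en}
\int|e|\,d\mu+\|F\|^2+\|G\|_{L^1}+v^2\le CE .
\end{equation}
By (\ref{om}), $\omega_\pm^2\le C(F^2+h'^2+q)$ on $\M$. Since
$\rho\le C+G$, it follows that
\begin{equation}\label{en2}
\int(F^2+\omega_\pm^2)\,d\mu\le CE .
\end{equation}

\subsection*{Resonant test functions}
Fix $m\ge2$ and put $\theta=\sqrt{mv}$. We claim that
\begin{equation}\label{mode}
m^2|\hat h_m|\le C\big(E^{1/2}\theta^{1/2}+E/\theta\big).
\end{equation}
For $\theta>1/2$ this follows from (\ref{en}). Let $\theta\le1/2$. Fix
smooth cutoffs $0\le\zeta,\chi\le1$, supported in $(0,\pi)$ and
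$(-1,1)$, and equal to $1$ on $[\frac\pi4,\frac{3\pi}4]$ and
$[-\frac12,\frac12]$ respectively. Define $w$, supported in $(-1,1)$,
by
\[
w(\cos\varphi)=\zeta(\varphi)\,\chi(\theta^{-1}\sin m\varphi)\cos m\varphi .
\]
Its support has measure at most $C\theta$, and
$\int w'^2\,dp\le Cm^2/\theta$. Put
\[
u(\phi,p)=e^{-im\phi}w(p),\qquad
u^0_\pm=e^{-im(\psi\pm\varphi)}w(\cos\varphi).
\]
Since $|u^0_+-u^0_-|=2|w(\cos\varphi)\sin m\varphi|$, we have
$\int|u^0_+-u^0_-|^2d\mu\le C\theta^3$. With $s=|h-1|+|h'|$,
\[
|u_\pm-u_\pm^0|\le\int_{-s(\psi)}^{s(\psi)}|w'(\cos\varphi+y)|\,dy .
\]
Apply Minkowski's inequality for fixed $\psi$, and use $\rho\le C+G$
and $|w|\le1$. We get
\[
\int|u_\pm-u^0_\pm|^2d\mu\le Cv^2m^2/\theta+C\|G\|_{L^1}
\le C(\theta^3+E).
\]
Multiply (\ref{coh}) by $u_+$ and integrate. By invariance,
\[
\int2F\sin\varphi\;u_+\,d\mu=\int\omega_-(u_--u_+)\,d\mu+\int eu_+\,d\mu .
\]
Replace $u_+$ by $u^0_+$ on the left. Then (\ref{en}) and (\ref{en2})
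give
\[
\Big|\int F\rho\,e^{-im\psi}d\psi\Big|\cdot
\Big|\int_0^\pi e^{-im\varphi}w(\cos\varphi)\sin^2\varphi\,d\varphi\Big|
\le C(E^{1/2}\theta^{3/2}+E).
\]
The second integral has real part at least $c\theta$. The function
$F\rho-h''=F(h-1+F+G)-G$ has $L^1$ norm at most $CE$. This proves
(\ref{mode}).

Summing over $m$, we obtain
\[
v^2=4\pi\sum_{m\ge2}m^2|\hat h_m|^2
\le C\sum_{m\ge2}\Big(\frac{Ev^{1/2}}{m^{3/2}}+\frac{E^2}{vm^3}\Big)
\le C\Big(Ev^{1/2}+\frac{E^2}{v}\Big).
\]
Hence $E\ge cv^{3/2}$, which proves (\ref{plane}).

Finally, consider an ellipse of eccentricity $e$. Chords missing the
focal segment lie on rotational invariant curves, and so belong to
$\M$ (see \cite[Proposition 2.1]{BT}). Crofton's formula gives
$\delta\le Ce$. Also $1-Pk_{\min}/2\pi\le Ce^2$ and
$1-4\pi A/P^2\ge ce^4$. So both sides of (\ref{plane}) have order
$e^3$.

\section{Billiards on the sphere and the hyperbolic plane}

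We prove (\ref{curved}) on the three surfaces at once. The idea is to
replace the lower bound for $a+b$ used in \cite{B3} by its tangent as
a function of $k$.

We have $\ct a+\ct b\ge2\ct\frac{a+b}2$. On $\R^2$ and $\mathbf H^2$
this is convexity. On $\mathbf S^2$, (\ref{mirror}) forces $a+b<\pi$,
and the inequality follows from $\sin a\sin b\le\sin^2\frac{a+b}2$.
Define $t=t(\varphi)\in(0,r]$ by $\ct t=\ct r/\sin\varphi$. On the
sphere both $t$ and $\frac{a+b}2$ lie in $(0,\pi/2)$, where $\cot$ is
convex. Using the tangent to $\ct$ at $t$, we get on $\M$
\[
\frac{a+b}2\ \ge\ \Phi:=t+\frac{\sn^2t}{\sin\varphi}\,(\ct r-k).
\]
The function $\Phi$ is defined on all of $\Omega$, and
\[
\Phi\le t+\sn t\cs t\le r+\sn r\cs r .
\]
The invariance of $\mu$ and Santal\'o's formula
$\int_\Omega L\,d\mu=2\pi A$ now give
\begin{equation}\label{sant}
\pi A\ge\int_\M\frac{a+b}2\,d\mu\ge
\int_\Omega\Phi\,d\mu-2P\delta\,(r+\sn r\cs r).
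\end{equation}
Direct integration yields
\[
\int_0^\pi t\sin\varphi\,d\varphi=\frac{\pi\sn r}{1+\cs r},\qquad
\int_0^\pi\sn^2t\,d\varphi=\frac{\pi\sn^2r}{1+\cs r}=\frac A2,
\]
and $\int k\,dx=2\pi\cs r$ by Gauss--Bonnet. Hence
$\int_\Omega\Phi\,d\mu=\pi P\sn r-\pi A\cs r$. Since
$A(1+\cs r)=2\pi\sn^2r$, inequality (\ref{sant}) is (\ref{curved}).

\section{The Riccati equation and half a derivative}

In this section $M$ is any closed $n$-manifold with $|\sec|\le1$. From
now on $c,C$ depend only on $n$, and $\|\cdot\|$ is the $L^2$ norm. We
use two facts about tensors of bounded rank.
\begin{itemize}
\item[(a)] $\|\nabla Y\|_{s-1}\le C\|Y\|_s$ for $-1\le s\le2$.
\item[(b)] Multiplication by a tensor of $C^1$ norm at most $1$ has
norm at most $C$ on $H^s$ for $|s|\le1$.
\end{itemize}
Both follow by duality and interpolation from the cases of
non-negative integer $s$. For $s=2$ in (a), integration by parts gives
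$\|\nabla^2Y\|^2\le\|\LL Y\|^2+C\|Y\|_1^2$, with no derivatives of the
curvature.

Let $X$ be the geodesic vector field, and put
\[
f(v)=\Ric(v,v),\qquad S=\delta+\max(0,-\Sc).
\]

\begin{lemma}\label{hopf}
There are bounded measurable functions $u,e$ on $\Omega$ such that
$f=Xu+e$ in the sense of distributions, and
\[
\|u\|^2+\|e\|^2+\|e\|_{L^1}\le CS .
\]
\end{lemma}

\begin{proof}
The construction of Hopf and Green \cite{H,G} gives a measurable field
of symmetric operators $U(v)$ on $v^\perp$, for $v\in\M$. It solves
$\dot U+U^2+R(\cdot,v)v=0$ along orbits, and its operator norm is at
most $1$. Put $u=-\tr U$, $e=-\tr U^2$ on $\M$, and $u=0$, $e=f$ on
$\Delta$. Then $f=Xu+e$ along every orbit, hence as distributions. So
$\int e=\Sc/n$. The positive part of $e$ has integral at most
$(n-1)\delta$, whence $\|e\|_{L^1}\le CS$. Finally, $|e|\le n-1$ and
$u^2\le(n-1)|e|$.
\end{proof}

\begin{proposition}\label{half}
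If $f=Xu+e$ with $u,e\in L^2(\Omega)$, then
$\|\Ric\|_{-1/2}\le C(\|u\|+\|e\|)$. In particular,
\begin{equation}\label{green}
\|\Ric\|_{-1/2}^2\le CS .
\end{equation}
\end{proposition}

\begin{proof}
Write $u=\sum u_m$ for the expansion in spherical harmonics on the
fibres. Functions of degree $m$ are identified with trace-free
symmetric $m$-tensors, and $X=X_++X_-$, where $X_\pm$ changes the
degree by $\pm1$. We need two facts from \cite{PSU}. Let
$\nabla^{\mathrm v}$ be the vertical gradient, $\nabla$ the horizontal
gradient including the direction of $X$, and $R=R(\cdot,v)v$. The
first fact is \cite[Lemma 2.1]{PSU}:
\begin{equation}\label{comm}
X\nabla-\nabla X=R\,\nabla^{\mathrm v}.
\end{equation}
The second is the Pestov identity for $w$ of degree $m\ge3$. In the
form given in \cite[Lemma 2.3]{CLMS}, after a non-negative term is
dropped, it reads
\[
\frac{(n+m-2)(n+2m-4)}{n+m-3}\|X_-w\|^2\le
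\frac{m(n+2m)}{m+1}\|X_+w\|^2+
\langle R\nabla^{\mathrm v}w,\nabla^{\mathrm v}w\rangle .
\]
The two coefficients equal $2m+n-2-\frac{n-2}{m+n-3}$ and
$2m+n-2-\frac{n-2}{m+1}$. Since
$\|\nabla^{\mathrm v}w\|^2=m(m+n-2)\|w\|^2$, we get
\begin{equation}\label{pestov}
\|X_-w\|^2\le(1+Cm^{-3})\|X_+w\|^2+Cm\|w\|^2 .
\end{equation}

\emph{Step 1: smoothing.} The operator $\LL=\nabla^*\nabla$ on $\Omega$
preserves degrees and agrees with the operator $\LL$ on tensors. For
an integer $N\ge1$ put $Q=N(N^2+\LL)^{-1}$. Then $\|Q\|\le1/N$ and
$\|\nabla Q\|\le1$. By (\ref{comm}), for smooth functions $a,b$,
\[
\langle[\LL,X]a,b\rangle=
-\langle R\nabla^{\mathrm v}a,\nabla b\rangle
-\langle\nabla a,R\nabla^{\mathrm v}b\rangle .
\]
Since $[X,Q]=N^{-1}Q[\LL,X]Q$, it follows that for $a$ of degree $m$
\begin{equation}\label{cq}
\|[X_\pm,Q]a\|\le C(m+1)N^{-2}\|a\| .
\end{equation}
By density, (\ref{cq}) holds for $a\in L^2$, and (\ref{pestov}) holds
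for $w\in H^1$.

\emph{Step 2: recursion.} Put $w_m=Qu_m$, $y_m=\|X_-w_m\|$ and
$b_m=\|e_m\|+\|u_{m-1}\|+\|u_{m+1}\|$. The function $f$ has components
of degrees $0$ and $2$ only. So for odd $m$ with $3\le m\le2N-1$ we
have $X_+u_m+X_-u_{m+2}=-e_{m+1}$. Applying $Q$ and using (\ref{cq}),
\[
\|X_+w_m\|\le y_{m+2}+Cb_{m+1}/N .
\]
Now (\ref{pestov}) gives
\[
y_m^2\le(1+Cm^{-3})\big(y_{m+2}+Cb_{m+1}/N\big)^2+Cm\|u_m\|^2/N^2 .
\]
Iterate downwards from $y_{2N+1}\le\|u_{2N+1}\|$. Use the inequality
$\sqrt{(x+y)^2+z^2}\le x+\sqrt{y^2+z^2}$ for $x,y\ge0$, and the
convergence of $\prod(1+Cm^{-3})$. With one more use of (\ref{cq}) we
obtain
\begin{align*}
\|QX_-u_3\|\le C\Big(\|u_{2N+1}\|+\frac{\|u_3\|}{N^2}
&+\frac1N\sum_{m=1}^{2N}b_m\\
&+\frac1N\Big(\sum_{m=1}^{2N}m\|u_m\|^2\Big)^{1/2}\Big).
\end{align*}
Square and sum over $N$. Hardy's inequality handles the third term,
and $\sum_{N\ge m/2}N^{-2}\le C/m$ handles the fourth. On the left,
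\[
\sum_{N\ge1}\frac{N^2}{(N^2+\lambda)^2}\ge\frac{c}{\sqrt{1+\lambda}}
\qquad(\lambda\ge0).
\]
By the spectral theorem, $\|X_-u_3\|_{-1/2}\le C(\|u\|+\|e\|)$.

\emph{Step 3: the Bianchi identity.} In degrees $0$ and $2$ the
equation says that $f=Xu_1+X_-u_3+e_0+e_2$. If $\beta$ is the one-form
corresponding to $u_1$, this means
\[
\Ric=\operatorname{Sym}\nabla\beta+Y,\qquad
\|\beta\|+\|Y\|_{-1/2}\le C(\|u\|+\|e\|).
\]
The operator $B=\operatorname{div}-\frac12d\tr$ annihilates $\Ric$,
and $2B\operatorname{Sym}\nabla\beta=-\LL\beta+\Ric\,\beta$. So
$\LL\beta=\Ric\,\beta+2BY$. By (a),
\[
\|\beta\|_{1/2}=\|(1+\LL)\beta\|_{-3/2}\le C(\|\beta\|+\|Y\|_{-1/2}).
\]
Using (a) again, $\|\Ric\|_{-1/2}\le C\|\beta\|_{1/2}+\|Y\|_{-1/2}$.
This proves the first claim, and (\ref{green}) follows from Lemma
\ref{hopf}.
\end{proof}

Part 2 of Theorem \ref{t2} follows from (\ref{green}), and it holds on
every closed manifold. For a metric $\phi\sum dx_j^2$ on a torus the
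total scalar curvature is
$\frac14(n-1)(n-2)\int\phi^{n/2-3}|d\phi|^2dx\ge0$. For $n=2$ it
vanishes by Gauss--Bonnet.

\section{Proof of the estimate for minimal geodesics}

From now on $M=\T^n$. It remains to control $\Sc$, which may be
negative.

Let $\alpha=(\alpha_1,\dots,\alpha_n)$ be harmonic one-forms, and let
$s_1,\dots,s_n$ be the singular values of $\alpha_x:T_xM\to\R^n$. Put
\[
d_\alpha^2=\sum(s_j-1)^2,\qquad \eta(\alpha)=\int d_\alpha^2,\qquad
\eta=\min_\alpha\eta(\alpha).
\]
Introduce the matrix $H=(\langle\alpha_j,\alpha_l\rangle)-I$ and the
tensor $\sigma=\sum\alpha_j\otimes\alpha_j-g$. Since
$|H|^2=|\sigma|^2=\sum(s_j^2-1)^2$,
\begin{equation}\label{sv}
c(1+|\alpha|)\,d_\alpha\le|H|=|\sigma|\le C(1+|\alpha|)\,d_\alpha .
\end{equation}
Bochner's formula $\LL\alpha_j=-\Ric\,\alpha_j$ gives
\begin{equation}\label{boch}
-\tfrac12\LL H_{jl}=\langle\nabla\alpha_j,\nabla\alpha_l\rangle
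+\Ric(\alpha_j,\alpha_l).
\end{equation}

We also need a pointwise bound. Pull $g$ back to the unit ball of
$T_xM$ by $\exp_x$. Near the origin there are harmonic coordinates of
a definite size in which the metric has bounded $C^{1,1/2}$ norm
\cite{JK}. There the $\alpha_j$ are differentials of harmonic
functions. So the interior Schauder estimates give
\begin{equation}\label{grad}
|\alpha|^2(x)+|\nabla\alpha|^2(x)\le C(1+J(x)),
\end{equation}
where $J(x)$ is the mean of $d_\alpha^2\circ\exp_x$ over that unit
ball. By the invariance of $\mu$, $\int J=\eta(\alpha)$.

\begin{proposition}\label{frame}
If $\eta(\alpha)=\eta$, then
\[
|\Sc|+\|\nabla\alpha\|^2+\|\Ric\|_{-1/2}^2\le C(\delta+\eta).
\]
\end{proposition}

\begin{proof}
Put $W=\delta+\eta+|\Sc|+\|\nabla\alpha\|^2$. Let $\epsilon<1/4$ be a
constant depending only on $n$, to be chosen below, and let
$Z=\{|H|>\epsilon\}$. By (\ref{sv}), $Z$ has volume at most $C\eta$.
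So by (\ref{grad})
\begin{equation}\label{bad}
\int_Z(1+|\alpha|^2+|\nabla\alpha|^2)\le C\eta .
\end{equation}
Let $0\le\chi\le1$ be a smooth function of $|H|^2$, equal to $1$ for
$|H|\le\epsilon$ and to $0$ for $|H|\ge2\epsilon$. Let $Y$ be either
$\chi\sigma$ or $\chi\sum H_{jl}\,\alpha_j\otimes\alpha_l$. Then
$\|Y\|^2\le C\eta$ and $\|Y\|_1^2\le CW$. By (\ref{green}) and
interpolation,
\begin{equation}\label{pair}
\Big|\int\langle\Ric,Y\rangle\Big|\le\|\Ric\|_{-1/2}\|Y\|_{1/2}
\le CW^{3/4}\eta^{1/4}.
\end{equation}
The integrated trace of (\ref{boch}) is
$\|\nabla\alpha\|^2+\Sc+\int\langle\Ric,\sigma\rangle=0$. By
(\ref{bad}) and (\ref{pair}),
\[
|\Sc|\le\|\nabla\alpha\|^2+C(\eta+W^{3/4}\eta^{1/4}).
\]
Next multiply (\ref{boch}) by $\chi H_{jl}$, sum and integrate. Using
(\ref{bad}) and (\ref{pair}) again,
\[
\tfrac12\int_{M\setminus Z}|\nabla H|^2\le
2\epsilon\|\nabla\alpha\|^2+C(\eta+W^{3/4}\eta^{1/4}).
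\]
The tensors $\nabla\alpha_m$ are symmetric. So if $e_j$ is the vector
dual to $\alpha_j$, then
\[
2\nabla\alpha_m(e_j,e_l)=e_jH_{lm}+e_lH_{jm}-e_mH_{jl}.
\]
Thus $|\nabla H|^2\ge c|\nabla\alpha|^2$ outside $Z$, with $c$
independent of $\epsilon$. For small $\epsilon$ we conclude, with
(\ref{bad}), that $\|\nabla\alpha\|^2\le C(\eta+W^{3/4}\eta^{1/4})$.
Altogether $W\le C(\delta+\eta+W^{3/4}\eta^{1/4})$, so
$W\le C(\delta+\eta)$. The bound for $\Ric$ follows from
(\ref{green}).
\end{proof}

We now estimate $\eta$ by the averaging argument of \cite{BI}. Let
$V=H_1(M;\R)$. Call a closed $V$-valued one-form \emph{tautological}
if its integral over each cycle is the class of that cycle. The stable
norm $\|\cdot\|_{st}$ on $V$ has the following properties
\cite{Bu,F}.
\begin{itemize}
\item[(i)] For a tautological form $\alpha$ and points $x,y$ of the
universal cover, $\|\int_x^y\alpha\|_{st}/d(x,y)\to1$ uniformly as
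$d(x,y)\to\infty$.
\item[(ii)] The dual norm of a cohomology class is the infimum of the
sup norms of its closed representatives.
\end{itemize}
By John's theorem, $V$ has a Euclidean norm
$|\cdot|\ge\|\cdot\|_{st}$ of the form
\[
|\xi|^2=\sum\lambda_j\ell_j(\xi)^2,\qquad \lambda_j>0,\quad\sum\lambda_j=n,
\]
where the functionals $\ell_j$ have dual norm one. Identify
$(V,|\cdot|)$ with $\R^n$, and let $\alpha$ be the harmonic
tautological form. A harmonic form minimizes the $L^2$ norm in its
class, so (ii) gives $\|\ell_j\circ\alpha\|\le1$. Hence
\[
\int_\Omega|\alpha(v)|^2d\mu=\frac1n\sum\lambda_j\|\ell_j\circ\alpha\|^2\le1 .
\]
On each unit tangent sphere the mean of
$(|\alpha(v)|^2-1)^2=\sigma(v,v)^2$ is at least $c|\sigma|^2$. By
(\ref{sv}), the mean of $(|\alpha(v)|-1)^2$ is then at least
$c\,d_\alpha^2$. Therefore
\[
c\,\eta\le\int_\Omega(|\alpha(v)|-1)^2d\mu\le2-2\int_\Omega|\alpha(v)|\,d\mu .
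\]
Let $\gamma_{v,t}$ be the geodesic segment of length $t$ with initial
vector $v$. The invariance of $\mu$ and the triangle inequality give,
for every $t>0$,
\begin{equation}\label{bi}
\eta\le C\Big(1-\int_\Omega\Big\|\frac1t\int_{\gamma_{v,t}}\alpha\Big\|_{st}d\mu\Big).
\end{equation}
Letting $t\to\infty$ and using (i), we get $\eta\le C\delta_*$. With
Proposition \ref{frame} this proves part 1 of Theorem \ref{t2}.

\section{Proof of the estimate for geodesics without conjugate points}

\begin{proposition}\label{main}
There is $\delta_0(n,D)>0$ with the following property. If
$\operatorname{diam}g\le D$, $\delta\le\delta_0$ and
$\eta(\alpha)=\eta$, then $d_\alpha\le1/2$ everywhere and
$\eta\le\delta$.
\end{proposition}

\begin{proof}
Suppose the statement fails for metrics $g_\nu$ with
$\delta_\nu\to0$. By Zamora's theorem \cite[Theorem 1]{Z}, a torus
with a lower Ricci bound and an upper diameter bound has a finite
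cover whose volume is bounded below and whose diameter is bounded
above in terms of these data. Pass to such covers. They have the same
first Betti number, so their harmonic one-forms are pull-backs, and
$\eta_\nu$, $\delta_\nu$ do not change. By the Cheeger--Gromov
compactness theorem \cite{P}, after taking a subsequence and applying
diffeomorphisms, the $g_\nu$ converge in $C^1$ to a metric on a fixed
torus. Below, $C'$ denotes constants independent of $\nu$.

\emph{Step 1: most segments minimize.} Fix $t\ge1$. Let $\mathcal N_t$
be the set of $v$ for which $\gamma_{v,t}$ does not minimize in the
universal cover $\widetilde M$. We claim that
\begin{equation}\label{cut}
\mu(\mathcal N_t)\le C(t)\,\delta_\nu,
\end{equation}
with $C(t)$ independent of $\nu$.

There is $t'$ with the following property. Any two paths
$[0,1]\to\widetilde M$ with common endpoints and energy at most
$(t+1)^2$ are homotopic, with fixed endpoints, through paths of energy
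less than $t'^2$. For a single metric this follows by approximation
with broken geodesics and compactness, because $\widetilde M$ is
simply connected with compact quotient. The $g_\nu$ are uniformly
equivalent, so one $t'$ serves for all $\nu$.

Fix $x\in\widetilde M$. For almost every $y$, all geodesics from $x$
to $y$ are non-degenerate, and none has length $t'$. The space of
paths from $x$ to $y$ of energy at most $t'^2$ then has the homotopy
type of a finite complex, with one $j$-cell for each geodesic of index
$j$ in it \cite[\S16]{Mi}. A component with $l$ vertices has at least
$l-1$ edges. The geodesics of length at most $t+1$ lie in one
component, and if there are any, one of them minimizes. Geodesics
starting in $\M$ have index $0$, and geodesics of index $1$ start in
$\Delta$. So the number of non-minimizing geodesics from $x$ to $y$ of
length at most $t+1$ which start in $\M$ does not exceed the number of
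geodesics of length at most $t'$ which start in $\Delta$.

Integrate over $y$. Let $A_v(s)$ be the normal Jacobi tensor with
$A_v(0)=0$, $A_v'(0)=I$. The area formula gives
\[
\int_t^{t+1}\!\!\int_{(\M\cap\mathcal N_t)_x}|\det A_v(s)|\,dv\,ds\le
\int_0^{t'}\!\!\int_{\Delta_x}|\det A_v(s)|\,dv\,ds,
\]
where the subscript $x$ denotes the fibre over $x$. We always have
$|\det A_v(s)|\le e^{(n-1)s}$. For $v\in\M$, the solution
$A_v'A_v^{-1}$ of the Riccati equation exists for all $s>0$, so it is
at least $-I$. Also $\det A_v(1)\ge(\sin1)^{n-1}$ by Rauch's theorem.
Hence $\det A_v(s)\ge ce^{-(n-1)s}$ for $s\ge1$. Integration over $x$
in a fundamental domain proves (\ref{cut}).

\emph{Step 2: $\eta_\nu\to0$.} Fix a tautological form $\alpha^0$ and
$\epsilon>0$. For large $\nu$ the metrics $g_\nu$, and hence their
stable norms, are as close as we please to those of one fixed member
of the sequence. Apply (i) to that member. For all large $t$ and
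$\nu$, every minimizing $g_\nu$-segment of length $t$ then satisfies
$\|\int\alpha^0\|_{st}\ge(1-\epsilon)t$.

The harmonic tautological form of $g_\nu$ is $\alpha^0+d\phi_\nu$,
where $\|d\phi_\nu\|\le C'$. By the Poincar\'e inequality we may take
$\|\phi_\nu\|\le C'$. Now (\ref{bi}), (\ref{cut}) and the invariance
of $\mu$ give
\[
\eta_\nu\le C\big(\epsilon+C'/t+C(t)\delta_\nu\big).
\]
Thus $\eta_\nu\to0$.

Drop the index $\nu$, and let $\alpha$ be the given minimizer of
$\eta(\alpha)$. The injectivity radius is bounded below, so the
Schauder estimates bound $\alpha$ and $\nabla\alpha$ uniformly. Hence
$d_\alpha$ is uniformly Lipschitz, and $\eta\to0$ implies
$\max d_\alpha\to0$. So it is the second conclusion which fails, and
we may assume $\delta<\eta$.

\emph{Step 3: a dominant Fourier mode.} The metric
$g_0=\sum\alpha_j\otimes\alpha_j$ is flat. We can write
$(M,g_0)=\R^n/\Gamma$, with $\alpha_j=dx_j$ and $g^{-1}=I+H$.
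Proposition \ref{frame} gives
\begin{equation}\label{small}
S+\|\nabla\alpha\|^2+\|H\|_1^2\le C\eta .
\end{equation}
Let $\hat H(k)$ be the mean of $He^{-ik\cdot x}$ with respect to $dx$.
Comparing $\alpha$ with $(I+\hat H(0))^{-1/2}\alpha$ and using
minimality, we get
\[
\eta\le C\sum_{k\ne0}|\hat H(k)|^2,\qquad\text{while}\qquad
\sum|k|^2|\hat H(k)|^2\le C\eta .
\]
So the frequencies $0<|k|\le C$ contribute at least $c\eta$ to the
first sum. The diameter bound keeps non-zero frequencies away from
$0$, so their number in this range is bounded. Along a subsequence we
can therefore choose frequencies $k_\nu$ such that
\[
k_\nu\to k\ne0,\qquad \eta^{-1/2}\hat H(k_\nu)\to K\ne0,
\]
where $K$ is a complex symmetric matrix.

The functions $x_j$ are harmonic, so the matrix
\[
\sqrt{\det g}\;g^{-1}=I+H-\tfrac12(\tr H)I+O(|H|^2)
\]
is divergence free. In the limit this gives
\begin{equation}\label{gauge}
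Kk=\tfrac12(\tr K)\,k .
\end{equation}

\emph{Step 4: the resonance.} Let $\psi\in C_c^\infty(\R^n)$. Put
$\xi=\alpha(v)$ and $w=e^{-ik_\nu\cdot x}\psi(\xi)$. The $O$-terms
below may depend on $\psi$. Since $X\xi=\nabla\alpha(v,v)$, we have
$Xw=-i(k_\nu\cdot\xi)w+O(|\nabla\alpha|)$. Lemma \ref{hopf} and
(\ref{small}) give
\begin{align*}
\Big|\int fw\,d\mu\Big|&\le\|u\|\,\|Xw\|+\|e\|_{L^1}\max|w|\\
&\le C\eta^{1/2}\big(\|(k\cdot\xi)\psi\|_{L^2(\mathbf S^{n-1})}+o(1)\big).
\end{align*}
On the other hand, the mean of $f\psi(\xi)$ over a fibre is
$\sum\Ric(\alpha_j,\alpha_l)\Psi_{jl}(H)$. Here the $\Psi_{jl}$ are
smooth functions of the matrix $H$, and $\Psi_{jl}(0)$ is the mean of
$\psi\,\xi_j\xi_l$ over $\mathbf S^{n-1}$. Substitute (\ref{boch}) and
integrate by parts. By (\ref{small}), all terms which are at least
quadratic in $H$, $\nabla H$, $\nabla\alpha$ contribute $O(\eta)$. So
\[
\int fw\,d\mu=-\tfrac12|k_\nu|^2\int_{\mathbf S^{n-1}}
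\psi(\xi)\,\hat H(k_\nu)(\xi,\xi)\,d\xi+O(\eta).
\]
Divide by $\eta^{1/2}$ and pass to the limit. For every $\psi$,
\[
|k|^2\Big|\int_{\mathbf S^{n-1}}\psi(\xi)K(\xi,\xi)\,d\xi\Big|\le
C\|(k\cdot\xi)\psi\|_{L^2(\mathbf S^{n-1})}.
\]
Suppose that $K(\xi_0,\xi_0)\ne0$ for a unit vector $\xi_0\perp k$.
Take for $\psi$ a bump near $\xi_0$ whose width in the direction of
$k$ is $r\to0$. The left side has order $r$ and the right side has
order $r^{3/2}$, which is impossible. So $K$ vanishes on
$k^\perp\times k^\perp$. By (\ref{gauge}),
$\tr K=K(k,k)/|k|^2=\frac12\tr K$. Hence $\tr K=0$, then $Kk=0$, and
finally $K=0$. This is a contradiction.
\end{proof}

We can now prove part 3 of Theorem \ref{t2}. Take $\alpha$ as in
Proposition \ref{main}. Then $g_0=\sum\alpha_j\otimes\alpha_j$ is a
flat metric, and $g_0-g=\sigma$. Proposition \ref{frame} and
(\ref{sv}) give
\[
\|\Ric\|_{-1/2}^2+\|\nabla\alpha\|^2+\|\sigma\|^2\le C\delta,
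\]
and (\ref{grad}) gives $|\alpha|+|\nabla\alpha|\le C$. By Bochner's
formula, $\LL\sigma$ is a sum of contractions of
$\Ric\otimes\alpha\otimes\alpha$ and of
$\nabla\alpha\otimes\nabla\alpha$. Using (b), we obtain
\[
\|\sigma\|_{3/2}=\|(1+\LL)\sigma\|_{-1/2}\le
C(\|\sigma\|+\|\Ric\|_{-1/2}+\|\nabla\alpha\|)\le C\sqrt\delta .
\]
If $\delta>\delta_0$, the last assertion of the theorem follows from
$\|\Ric\|_{-1/2}\le C$. The proof of Theorem \ref{t2} is complete.

\section{Sharpness of the estimates for geodesic flows}

We prove Corollary \ref{cor}. For $s\ge1/2$ we have
$\|\Ric\|_{-s}\le\|\Ric\|_{-1/2}\le C$. For $s\le1/2$, interpolation
with $\|\Ric\|_0\le C$ gives
$\|\Ric\|_{-s}\le C\|\Ric\|_{-1/2}^{2s}$. So the stated conditions on
$p$ are sufficient by Theorem \ref{t2}.

For necessity consider metrics $\phi(x_1)\sum dx_j^2$. The momentum
$p'=(p_2,\dots,p_n)$ is conserved. If $|p'|^2<\min\phi$, the geodesic
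is calibrated by one of the closed forms
\[
\pm\sqrt{\phi-|p'|^2}\,dx_1+\textstyle\sum_{j\ge2}p_j\,dx_j
\]
of unit length, so it is minimal. Otherwise its Euclidean unit
direction $\xi$ satisfies $\xi_1^2\le1-(\min\phi)/\phi$. Hence
\begin{equation}\label{upper}
\delta\le\delta_*\le C\int\sqrt{1-(\min\phi)/\phi}\,.
\end{equation}

First take $\phi=1+\varepsilon\cos x_1$ on $(\R/2\pi\mathbf Z)^n$. Its
sectional curvatures are at most $C_0\varepsilon$ in absolute value,
with $C_0=C_0(n)$. Multiply the metric by $C_0\varepsilon$. The
resulting metric $g$ has $|\sec|\le1$, its diameter tends to zero with
$\varepsilon$, and its scalar curvature is
$(n-1)C_0^{-1}\cos x_1+O(\varepsilon)$. The tensor $Y=\cos x_1\cdot g$
satisfies $\int\langle\Ric,Y\rangle\ge c$, and
$\|Y\|_s\le C\varepsilon^{-s/2}$ for $0\le s\le1$. Thus
\[
\|\Ric\|_{-s}\ge c\,\varepsilon^{s/2}\quad(0\le s\le1),\qquad
\delta\le\delta_*\le C\sqrt\varepsilon .
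\]
This forces $p\ge1/s$ when $s\le1/2$. With Theorem \ref{t2} it also
justifies Example \ref{ex}.

Next let $\phi-1$ be a fixed non-negative bump, let the period $\ell$
of $x_1$ tend to infinity, and rescale by a fixed constant so that
$|\sec|\le1$. By (\ref{upper}), $\delta_*=O(1/\ell)$. For each
$s\ge0$, $\|\Ric\|_s^2$ has order $1/\ell$. So
$\|\Ric\|_{-s}\ge\|\Ric\|_0^2/\|\Ric\|_s$ has order at least
$\ell^{-1/2}$, which forces $p\ge2$ in part 1. Both families are
conformally flat, so they have $\Sc\ge0$. This proves the corollary.

\end{document}
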